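\documentclass[12pt]{amsart}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{amsmath,amssymb,times}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
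\newcommand{\ft}{\mathfrak{t}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\subjclass{Primary 22E46; Secondary 14L24, 14M15, 20G05}

\title[A tensor product relationship between $\SL_{2n}$ and $\Spin_{2n+1}$]
{A tensor product relationship between special linear group and odd spin group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A twisted character identity matches the irreducible representations of
$\Spin_{2n+1}(\C)$ with the selfdual irreducible representations of
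$\SL_{2n}(\C)$. We show that this matching preserves, in both directions, the
existence of an invariant vector in a tensor product, provided two of the
highest weights have nonzero last coordinate. Equivalently, for such weights the
saturation theorem holds for $\Spin_{2n+1}(\C)$ with no saturation factor. This
proves a conjecture of Prasad and Wagh, and the saturation conjecture for
regular weights in type $B$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be the group $\SL_{2n}(\C)$, with its diagram automorphism $\sigma$, and
let $H$ be the group $\Spin_{2n+1}(\C)$. An irreducible representation
$\pi_\lambda$ of $H$ is given by its highest weight
$\lambda=(\lambda_1\geq\cdots\geq\lambda_n\geq 0)$. The coordinates are either all
in $\Z$ or all in $\frac12+\Z$, and in the second case $\lambda$ is called
\emph{spinorial}. To $\pi_\lambda$ one attaches the selfdual representation
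$BC(\pi_\lambda)$ of $G$ with highest weight
$(\lambda_1,\dots,\lambda_n,-\lambda_n,\dots,-\lambda_1)$. By a theorem of
Jantzen, cf.\ \cite{KLP}, the $\sigma$-twisted character of $BC(\pi_\lambda)$ is
the character of $\pi_\lambda$. This identity is the model for the relation
between symmetric and hyperoctahedral groups in the work of L\"ubeck and Prasad
\cite{LP}, and we follow them in calling $BC$ the basechange map.

It is natural to ask how much of the representation theory of $H$ can be read off
from $G$ through this map. For tensor products, the question is about two
implications.
\begin{enumerate}
\item If $\pi_1\otimes\cdots\otimes\pi_s$ has a nonzero $H$-invariant vector,
then $BC(\pi_1)\otimes\cdots\otimes BC(\pi_s)$ has a nonzero $G$-invariant vector.
\item If $BC(\pi_1)\otimes\cdots\otimes BC(\pi_s)$ has a nonzero $G$-invariant
vector, then $\pi_1\otimes\cdots\otimes\pi_s$ has a nonzero $H$-invariant vector.
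\end{enumerate}
The first is always true, because the dimension of the space of $H$-invariants is
the trace of $\sigma$ on the space of $G$-invariants \cite{HS}. The second says
that this trace is nonzero on a nonzero space. The character identity gives no
information on this, and the second implication is false in general. On the basis
of computer calculations, Prasad and Wagh \cite{PW} conjectured that it holds for
three factors, one of which is spinorial.

Our main result, Theorem \ref{main}, is the equivalence
$$
\big(\pi_{\lambda^1}\otimes\cdots\otimes\pi_{\lambda^s}\big)^H\neq 0
\iff
\big(BC(\pi_{\lambda^1})\otimes\cdots\otimes BC(\pi_{\lambda^s})\big)^G\neq 0,
$$
for all $n$ and $s$, whenever $\lambda^i_n\neq 0$ for at least two values of $i$.
Both sides vanish if exactly one weight is spinorial, so the conjecture of Prasad
and Wagh follows. The example in \S\ref{sec:example} shows that `two' cannot be
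replaced by `one' for any $n\geq 2$.

In view of the work of Knutson and Tao \cite{KT}, the equivalence is a saturation
theorem for $H$. Under the same hypothesis, and if $\sum\lambda^i$ lies in the
root lattice,
$$
\big(\pi_{m\lambda^1}\otimes\cdots\otimes\pi_{m\lambda^s}\big)^H\neq 0
\text{ for some } m\geq 1
\ \Longrightarrow\
\big(\pi_{\lambda^1}\otimes\cdots\otimes\pi_{\lambda^s}\big)^H\neq 0 .
$$
Earlier theorems for these groups reach this conclusion only after multiplying the
weights by a \emph{saturation factor}. The factor $4$ is due to Kapovich and
Millson \cite{KM2}. The factor $2$ is due to Belkale and Kumar \cite{BK} for
$\SO_{2n+1}$, see also Sam \cite{Sa}, and to Hong and Shen \cite{HS} for
$\Spin_{2n+1}$. The case $n=2$ was worked out completely in \cite{KM1}, where it is
also conjectured that no factor is needed for regular weights of any simple group.
Theorem \ref{main} proves that conjecture in type $B$. Saturation without a factor
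was proved by Min \cite{Mi} in the stable range, where the rank is large compared
with the weights; there all the last coordinates vanish, so that result is disjoint
from ours. As applications we obtain Kostant's conjecture on
$\pi_\rho\otimes\pi_\rho$ in type $B$, and a saturation theorem for $\Sp_{2n}$ up
to a vertical strip. We do not treat the even spin groups.

The proof begins as in the geometric proofs of saturation for $\GL_n$
\cite{Sch, DW, Be}, and in their variant with Pfaffians \cite{Sa}. An invariant
exists as soon as two linear subspaces, depending on general parameters, meet
trivially. Suppose that $\psi$ lies in the intersection. For an orthogonal group
there is a new difficulty, namely that $\psi$ can be composed with its adjoint,
and the work is to show that $\psi^*\psi=0$. In \S\ref{sec:nil} we show that
$\psi^*\psi$ is nilpotent in a strong sense. This is where the two nonzero last
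coordinates are used, through a deformation argument and Scott's inequality
\cite{Sco}. In \S\ref{sec:laumon} we show that nilpotence forces vanishing, by
proving a selfadjoint variant of Laumon's theorem \cite{La} that a general vector
bundle has no nonzero nilpotent Higgs field. A transversality theorem of Sottile
\cite{So} then allows us to forget the quadratic forms, and to conclude by the
theorem of Knutson and Tao.

\section{Basechange of representations}\label{sec:bc}

We record here the two known theorems that frame the problem. The weight of
$BC(\pi_\lambda)$ written in the introduction is to be read modulo the real
multiples of $(1,\dots,1)$. For instance the spin representation, of highest weight
$\omega=(\frac12,\dots,\frac12)$, has basechange $\bigwedge^n\C^{2n}$. We let
$\sigma$ act on $BC(\pi_\lambda)$ so as to fix the highest weight vector.

\begin{thm}[Hong--Shen \cite{HS}]\label{HS}
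For irreducible representations $\pi_1,\dots,\pi_s$ of $H$, the trace of $\sigma$
on $(\bigotimes_i BC(\pi_i))^G$ equals $\dim(\bigotimes_i\pi_i)^H$.
\end{thm}

\begin{thm}[Klyachko \cite{Kl}, Knutson--Tao \cite{KT}; see \cite{Fu, Be}]\label{KT}
Let $\mu^1,\dots,\mu^s$ be dominant integral weights of $\GL_m(\C)$. The tensor
product of the corresponding irreducible representations has a nonzero invariant
vector if and only if there are Hermitian $m\times m$ matrices with spectra
$\mu^1,\dots,\mu^s$ and with sum zero.
\end{thm}

\begin{definition}
A tuple $(\lambda^1,\dots,\lambda^s)$ of dominant weights of $H$ is called
\emph{admissible} if its sum lies in the root lattice $\Z^n$, i.e., if an even
number of the $\lambda^i$ are spinorial. It is called a \emph{Horn tuple} if there
are Hermitian $2n\times 2n$ matrices with sum zero and with spectra
$(\lambda^i_1,\dots,\lambda^i_n,-\lambda^i_n,\dots,-\lambda^i_1)$, $1\leq i\leq s$.
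\end{definition}

For an admissible tuple we choose numbers $c_i$ with $\sum c_i=0$, such that
$c_i=\pm\frac12$ if $\lambda^i$ is spinorial and $c_i=0$ otherwise.

\begin{prop}\label{horn}
The space $(\bigotimes_i BC(\pi_{\lambda^i}))^G$ is nonzero if and only if
$(\lambda^1,\dots,\lambda^s)$ is an admissible Horn tuple.
\end{prop}

\begin{proof}
The central character of $BC(\pi_\lambda)$ has order two if $\lambda$ is spinorial,
and is trivial otherwise. So admissibility is necessary. For an admissible tuple,
add $c_i$ to all the entries of the $i$-th spectrum, and apply Theorem \ref{KT} to
the resulting integral weights of $\GL_{2n}(\C)$.
\end{proof}

\section{An example}\label{sec:example}

Let $n\geq 2$, and consider the admissible triple
$$
\lambda^1=(2,\dots,2,0),\qquad \lambda^2=(2,0,\dots,0),\qquad
\lambda^3=(2,\dots,2,1).
$$
Exactly one of these weights has nonzero last coordinate.

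This is a Horn triple. Indeed, two Hermitian $2\times 2$ matrices with spectra
$(2,0)$ and $(0,-2)$ can have a sum with spectrum $(t,-t)$ for any $0\leq t\leq 2$.
Take one such block with $t=1$, and another with $t=2$ in which the roles of the
first two matrices are exchanged. Complete these by $n-2$ copies of each of the
scalar triples $(2,0,-2)$ and $(-2,0,2)$. By Proposition \ref{horn}, the tensor
product of the three basechanges has a $G$-invariant.

On the other hand, the three partitions have $2n$ nonzero parts in all, and their
total size $4n-1$ is odd. Thus
$\pi_{\lambda^1}\otimes\pi_{\lambda^2}\otimes\pi_{\lambda^3}$ embeds in the space of
polynomials of odd degree in $2n$ vectors of $\C^{2n+1}$. The
$\SO_{2n+1}$-invariants of $2n$ vectors are generated by their inner products, and
so have even degree. Hence there is no $H$-invariant.

\section{Invariants from spinors}\label{sec:spinors}

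This section turns the problem into one of linear algebra. Fix an admissible tuple
$(\lambda^1,\dots,\lambda^s)$. By adding zero weights we assume that $s\geq 3$.

All quadratic spaces are complex and nondegenerate. A \emph{Lagrangian} is an
isotropic subspace of half the dimension, and the Lagrangians of a nonzero space of
even dimension fall into two connected families. Filtrations $E^{\geq a}$ are
decreasing and indexed by real numbers. The \emph{weights} of a filtration are the
numbers $a$, counted with multiplicity $\dim E(a)$, where $E(a)=E^{\geq a}/E^{>a}$.
A filtration of a quadratic space is \emph{selfdual} if
$(E^{\geq a})^\perp=E^{>-a}$ for all $a$. A linear map of filtered spaces is called
\emph{raising} if it takes the step $\geq a$ into the step $>a$ for every $a$.

Let $V$ be a quadratic space of dimension $N=2n+1$, so that $H=\Spin(V)$. By a
\emph{flag of type $\lambda$} we mean a filtration of $V$ with weights
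$\lambda_1,\dots,\lambda_n,0,-\lambda_n,\dots,-\lambda_1$.

Choose large integers $K_i\geq 2\lambda^i_1$ with $K_i\equiv 2\lambda^i_1 \pmod 2$,
any two of which differ by at most one. By admissibility $\sum K_i=2d$ is even, and
we have $K_i\leq d$ since $s\geq 3$. In the list
$$
\tfrac{K_i-1}{2},\ \tfrac{K_i-3}{2},\ \dots,\ -\tfrac{K_i-1}{2}
$$
replace by $0$ the $2\lambda^i_n$ numbers of absolute value less than
$\lambda^i_n$. Let $W_i$ be a quadratic space of dimension $K_i$, with a selfdual
filtration having these weights; this filtration is fixed once and for all. Let
$W=\bigoplus W_i$ be the orthogonal sum, and $p_i$ the projection onto $W_i$.

Given flags $F=(F_1,\dots,F_s)$ of types $\lambda^1,\dots,\lambda^s$, we filter
$V\otimes W_i$ using $F_i$, and put
$$
\Lambda^-=\bigoplus_i (V\otimes W_i)^{>0},\qquad
\Lambda^+=\bigoplus_i (V\otimes W_i)^{\geq 0}.
$$
A nonzero weight of $F_i$ is never a weight of $W_i$. Therefore
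$$
Z:=\Lambda^+/\Lambda^-=\bigoplus_i Z_i,\qquad Z_i=V(0)\otimes W_i(0),\qquad
\dim Z_i=2\lambda^i_n,
$$
where $V(0)$ refers to $F_i$, and is a line whenever $Z_i\neq 0$. For a subspace
$A\subset W$ of dimension $d$, put
$$
\cK^\pm=(V\otimes A)\cap\Lambda^\pm .
$$

Suppose that the flags are selfdual and that $A$ is Lagrangian. Then
$\Lambda^+=(\Lambda^-)^\perp$ in the quadratic space $V\otimes W$, and $V\otimes A$
is Lagrangian. It follows that $\cL=\cK^+/\cK^-$ is a Lagrangian in $Z$.

\begin{prop}\label{spinor}
If $\cK^-=0$ for some selfdual flags and some Lagrangian $A$, then
$(\pi_{\lambda^1}\otimes\cdots\otimes\pi_{\lambda^s})^H\neq 0$.
\end{prop}

\begin{proof}
Choose a Lagrangian of $Z$ complementary to $\cL$. Its inverse image
$\Lambda\subset\Lambda^+$ is a Lagrangian of $V\otimes W$ meeting $V\otimes A$
trivially.

Let $\mathbb S$ be the full spinor module of $V\otimes W$. Recall from \cite{Ch}
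that a Lagrangian $L$ determines a pure spinor $u_L\in\mathbb S$, unique up to a
scalar. An element $X\in\so(V\otimes W)$ preserving $L$ acts on $u_L$ by
$\frac12\tr(X|_L)$. Moreover $\mathbb S$ has an invariant bilinear form for which
$\langle u_L,u_{L'}\rangle\neq 0$ exactly when $L\cap L'=0$.

The group $H^s$ acts on $\bigoplus V\otimes W_i$, and hence on $\mathbb S$. A Borel
subgroup of $H$ preserving $F_i$ acts trivially on $Z_i$. So $\Lambda$ is stable
under a Borel subgroup of $H^s$, and $u_\Lambda$ is a highest weight vector. The
space $W_i$ has $K_i/2+\lambda^i_j$ weights greater than $-\lambda^i_j$, and
$K_i/2-\lambda^i_j$ weights greater than $\lambda^i_j$. Hence the weight of
$u_\Lambda$ is $(\lambda^1,\dots,\lambda^s)$, and $u_\Lambda$ generates a copy of
$\pi_{\lambda^1}\boxtimes\cdots\boxtimes\pi_{\lambda^s}$. The linear form
$\langle u_{V\otimes A},\cdot\,\rangle$ is invariant under the diagonal $H$, and is
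nonzero on $u_\Lambda$.
\end{proof}

If the quadratic forms are ignored, the vanishing of $\cK^-$ follows from the
theorem of Knutson and Tao. The argument is a standard one, cf.\ \cite{DW, Be}.

\begin{prop}\label{typeA}
Suppose that $(\lambda^1,\dots,\lambda^s)$ is a Horn tuple. Then $\cK^-=0$ if
$(F,A)$ is general among all tuples of flags of the given types, not necessarily
selfdual, and all $A\in\Gr(d,W)$.
\end{prop}

\begin{proof}
It suffices to find one such $(F,A)$. Let $\mu^i$ be the partition obtained by
adding $K_i/2$ to each entry of
$(\lambda^i_1,\dots,\lambda^i_n,c_i,-\lambda^i_n,\dots,-\lambda^i_1)$. Its diagram
fits in an $N\times K_i$ rectangle, and $\sum|\mu^i|=Nd$. Adjoin the $1\times 1$
blocks $c_i$ to the given Hermitian matrices. Theorem \ref{KT} then shows that the
product of Schur functors $\bigotimes S_{\mu^i}V$ has a nonzero $\SL(V)$-invariant.

For each $i$ take bases $(v_a)$ of $V$ and $(w_b)$ of $W_i$, and let $M_i$ be the
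span of the $v_a\otimes w_b$ with $b\leq\mu^i_a$. By skew Howe duality \cite{Ho},
as the bases vary, the Pl\"ucker vectors of the $M_i$ span a multiple of
$S_{\mu^i}V$. Thus the span of the Pl\"ucker vectors of the spaces
$M=\bigoplus M_i$ contains a nonzero $\SL(V)$-invariant element of
$\bigwedge^{Nd}(V\otimes W)$. This element has nonzero wedge product with some
invariant of the same degree. Again by skew Howe duality, these invariants form an
irreducible $\GL(W)$-module, so they are spanned by the Pl\"ucker vectors of the
spaces $V\otimes A$. Hence $M\cap(V\otimes A)=0$ for some $M$ and $A$.

After applying an element of $\prod\GL(W_i)$, the bases $(w_b)$ are adapted to our
filtrations, in decreasing order of weights. For the flags $F_i$ defined in the
same way by the bases $(v_a)$, we have $\Lambda^-\subset M$.
\end{proof}

\section{Nilpotence}\label{sec:nil}

From now on we assume that $\lambda^1_n\neq 0$ and $\lambda^2_n\neq 0$.

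Let $\cG$ be one of the two families of Lagrangians of $W$. The pairs $(F,A)$, with
$F$ a tuple of selfdual flags and $A\in\cG$, form a smooth irreducible variety. Let
$\cP$ be the open subset where $\dim\cK^-$ is smallest. Since
$\dim\cK^+=\dim\cK^-+\frac12\dim Z$, both $\cK^-$ and $\cK^+$ are vector bundles on
$\cP$. They are kernels of bundle maps of constant rank, so their formation
commutes with base change.

We regard $\phi\in V\otimes W$ as a map $W\to V$, with adjoint $\phi^*:V\to W$, and
we write $\phi_i$ for its restriction to $W_i$. The form on $V\otimes W$ is
$(\phi,\psi)=\tr(\phi\psi^*)$. We have $\phi\in V\otimes A$ if and only if
$\phi^*(V)\subset A$, and in that case $\sum_i\phi_i\phi_i^*=0$. If
$\phi\in\Lambda^+$ and $\psi\in\Lambda^-$, then $\phi_i\psi_i^*$ is raising for
$F_i$, and $\psi_i^*\phi_i$ is raising on $W_i$.

This section is devoted to the following proposition.

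\begin{prop}\label{nilpotent}
At every point of $\cP$, for all $\psi\in\cK^-$, all $k\geq 1$ and all indices
$i_1,\dots,i_k$,
$$
\tr\big(\psi_{i_1}\psi_{i_1}^*\cdots\psi_{i_k}\psi_{i_k}^*\big)=0 .
$$
\end{prop}

We prove it by playing $\psi$ against the elements of the larger space $\cK^+$.

\begin{lemma}\label{commute}
At every point of $\cP$, for $\phi\in\cK^+$ and $\psi\in\cK^-$, we have
$\phi^*\psi=\psi^*\phi$, and $\phi_i\psi_i^*=\psi_i\phi_i^*$ for all $i$.
\end{lemma}

\begin{proof}
Move $A$ along $\exp(tX)$ with $X\in\so(W)$, and extend $\psi$ to a section of
$\cK^-$ along this curve. Its derivative satisfies $\dot\psi\in\Lambda^-$ and
$\dot\psi-X\cdot\psi\in V\otimes A$. As $\phi$ is orthogonal to both these spaces,
$(X\cdot\psi,\phi)=0$. This holds for all $X\in\so(W)$, so $\phi^*\psi$ is
selfadjoint. Similarly, moving $F_i$ along $\exp(tX)$ with $X\in\so(V)$ gives
$\dot\psi\in V\otimes A$ and $\dot\psi-X\psi_i\in\Lambda^-$. Hence
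$(X\psi_i,\phi_i)=0$, and $\psi_i\phi_i^*$ is selfadjoint.
\end{proof}

\begin{lemma}\label{nonnil}
For a general point $(F,A,\phi)$ of the total space of $\cK^+$, one of the
operators $\phi_i\phi_i^*$ is not nilpotent.
\end{lemma}

\begin{proof}
The number $\tr(\phi_i\phi_i^*)$ is the value of the quadratic form on the
component of $\phi$ in $Z_i$. Suppose that these numbers all vanish identically.
Then at every point of $\cP$ the projections $\cL_i\subset Z_i$ of $\cL$ are
isotropic. By counting dimensions, each $\cL_i$ is a Lagrangian. We may view
$\cL_1$ as a Lagrangian in the fixed nonzero space $W_1(0)$, and the family to
which it belongs is constant because $\cP$ is connected.

For $i=1,2$, let $r_i$ be the reflection of $W$ in a non-isotropic vector of
$W_i^{\geq 0}$. The element $r_1r_2\in\SO(W)$ preserves $\cG$ and the filtrations of
all the $W_i$, and so it acts on $\cP$. But it acts on $W_1(0)$ by a reflection,
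and therefore changes the family of $\cL_1$. This is a contradiction.
\end{proof}

Fix $\phi\in\cK^+$ and $\psi\in\cK^-$ at a point of $\cP$, and put
$$
N_i=\phi_i\phi_i^*,\qquad N_i'=\phi_i\psi_i^* .
$$
By Lemma \ref{commute}, these are selfadjoint operators on $V$ satisfying
\begin{equation}\label{prime}
N_i'N_j=N_iN_j'\qquad\text{for all } i,j .
\end{equation}
Moreover $\sum N_i=0$, and each $N_i'$ is nilpotent because it is raising.

For large $m$, let $I$ be the sum of the images of all words of length $m$ in the
$N_i$, and let $J=I^\perp$ be the intersection of their kernels. These spaces do
not depend on $m$. They are stable under the $N_i$ and, by \eqref{prime}, under the
$N_i'$. On the quadratic space
$$
\overline V=I/(I\cap J)
$$
we have $\sum\im N_i=\overline V$ and $\bigcap\ker N_i=0$. If $\sum N_iv_i=0$ in
$\overline V$, then \eqref{prime} shows that $\sum N_i'v_i$ is killed by every
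$N_j$, and so is zero. Hence there is a unique operator $T$ on $\overline V$ with
$$
TN_i=N_i'\qquad\text{for all } i .
$$
By \eqref{prime}, $T$ commutes with all the $N_i$. It is then selfadjoint, by
uniqueness.

\begin{lemma}\label{T}
If one of the $N_i$ is not nilpotent, then $T$ is nilpotent.
\end{lemma}

\begin{proof}
Write $\overline V=P\oplus Q$, with $T$ nilpotent on $P$ and invertible on $Q$. The
decomposition is orthogonal, and stable under the $N_i$. On $Q$, each
$N_i=T^{-1}N_i'$ is nilpotent. Each $N_i$ is also nilpotent on $V/I$ and on $J$. So
some $N_i$ has a nonzero eigenvalue on $P$. Suppose that $Q\neq 0$. We will
construct a first order deformation of $\phi$ which $\psi$ cannot follow.

\vspace{2mm}
\noindent{\bf Step 1:} \emph{A deformation on $\overline V$.}
In the complex $Q\to\bigoplus_i\im(N_i|_Q)\to Q$, given by $(N_i)$ and by the sum,
the first map is injective and the second is surjective. This gives Scott's
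inequality
$$
\sum_i\rk(N_i|_Q)\geq 2\dim Q .
$$
Put $N_i|_P$ in triangular form. We see that the rank of $\ad N_i$ on $\Hom(P,Q)$
is at least $\sum_c\rk((N_i-c)|_Q)$, where $c$ runs over the eigenvalues of
$N_i|_P$ with multiplicity. This is at least $\dim P\cdot\rk(N_i|_Q)$, and is
larger if some $c$ is nonzero. Therefore
$$
\sum_i\rk\big(\ad N_i|_{\Hom(P,Q)}\big)>2\dim\Hom(P,Q).
$$
Thus the complex $\Hom(P,Q)\to\bigoplus_i\im(\ad N_i)\to\Hom(P,Q)$, familiar from
the additive Deligne--Simpson problem \cite{CB}, is not exact in the middle. In
other words, there are $x_i\in\Hom(P,Q)\subset\End\overline V$ with
$\sum[x_i,N_i]=0$, such that
\begin{equation}\label{nontrivial}
\text{no } x\in\Hom(P,Q) \text{ satisfies } [x_i,N_i]=[x,N_i] \text{ for all } i .
\end{equation}

\vspace{2mm}
\noindent{\bf Step 2:} \emph{Lifting to $V$.}
Let $E=\Hom(V/J,I)\subset\End V$. It is stable under taking adjoints, and it maps
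onto $\End\overline V$. The kernel $E_0$ of this map is an extension of
$\Hom(V/(I+J),\overline V)$ by $\Hom(V/J,I\cap J)$.

We claim that the map $\delta(f_1,\dots,f_s)=\sum[f_i,N_i]$ takes $E_0^s$ onto
$E_0$. Both $I\cap J$ and $V/(I+J)$ have stable filtrations whose quotients are
lines killed by all the $N_i$. So it suffices to treat the spaces $\Hom(V/J,\C)$
and $\Hom(\C,\overline V)$. On the first, $\delta=\sum f_iN_i$ is surjective since
$\bigcap\ker N_i=0$ on $V/J$. On the second, $\delta=-\sum N_if_i$ is surjective
since $\sum\im N_i=\overline V$. This proves the claim.

Hence the $x_i$ have lifts $\tilde x_i\in E$ with $\sum[\tilde x_i,N_i]=0$. Put
$X_i=\tilde x_i-\tilde x_i^*$. Then
$$
X_i\in E\cap\so(V),\qquad \sum_i[X_i,N_i]=0,
$$
and the image of $X_i$ in $\End\overline V$ has component $x_i$ in $\Hom(P,Q)$.

\vspace{2mm}
\noindent{\bf Step 3:} \emph{Deforming $F$, $A$ and $\phi$.}
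Over $\C[\eps]$, with $\eps^2=0$, put $F_i(\eps)=(1+\eps X_i)F_i$ and
$\phi(\eps)=\phi+\eps\dot\phi$, where $\dot\phi_i=X_i\phi_i$. Since the $X_i$ kill
$J$, and $\ker\phi^*\subset J$, the map $\dot\phi^*$ vanishes on $\ker\phi^*$. So
$\phi^*v\mapsto\dot\phi^*v$ defines a map from $\phi^*(V)\subset A$ to $W/A=A^*$.
The resulting bilinear form on $\phi^*(V)$ is alternating, because
$\sum[X_i,N_i]=0$. The map therefore extends to an alternating map $A\to A^*$,
which is a first order deformation $A(\eps)$ of $A$ in $\cG$. By construction,
$\phi(\eps)$ is an element of $\cK^+$ at the $\C[\eps]$-point $(F(\eps),A(\eps))$ of
$\cP$.

Since $\cK^-$ is a vector bundle, $\psi$ extends to an element $\psi(\eps)$ of
$\cK^-$ at this point. The identities of Lemma \ref{commute} hold on the smooth
variety $\cK^+\times_\cP\cK^-$, and hence on its $\C[\eps]$-points. So the operators
$N_i(\eps)=N_i+\eps[X_i,N_i]$ and $N_i'(\eps)$ are selfadjoint and satisfy
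\eqref{prime}.

As $[X_i,N_i]\in E$, the $N_i(\eps)$ preserve $I[\eps]$, and act on
$V[\eps]/I[\eps]$ as the $N_i$ do. Together with Nakayama's lemma, this shows that
$I[\eps]$ is the sum of the images of the long words in the $N_i(\eps)$. Hence
$I[\eps]$ and its orthogonal $J[\eps]$ are stable under the $N_i'(\eps)$. On
$\overline V[\eps]$, the images of the $N_i(\eps)$ still span, and their kernels
still meet in zero. The construction of $T$ can thus be repeated over $\C[\eps]$,
and gives an operator $T+\eps\dot T$ commuting with all the $N_i(\eps)$. That is,
$$
[\dot T,N_i]+[T,[X_i,N_i]]=0\qquad\text{on }\overline V .
$$
Take components in $\Hom(P,Q)$, and let $y$ be the component of $\dot T$. On
$\Hom(P,Q)$ the operator $\ad T$ is invertible and commutes with $\ad N_i$. We get
$[x_i,N_i]=[x,N_i]$ for all $i$, with $x=-(\ad T)^{-1}y$. This contradicts
\eqref{nontrivial}.
\end{proof}

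\begin{proof}[Proof of Proposition \ref{nilpotent}]
Let $\phi$ be general as in Lemma \ref{nonnil}. We first check that
$B=N'_{i_1}N_{i_2}\cdots N_{i_k}$ is nilpotent. This is known for $k=1$, so let
$k\geq 2$. On $\overline V$ we have $B=TN_{i_1}\cdots N_{i_k}$, which is nilpotent by
Lemma \ref{T}. In a high power of $B$, all the primes can be moved to the left by
\eqref{prime}, leaving a long word in the $N_i$ on the right. So $B$ is nilpotent
on $V/I$ and on $I\cap J$ as well.

Now consider the polynomial
$f(\phi)=\tr(\phi_{i_1}\phi_{i_1}^*\cdots\phi_{i_k}\phi_{i_k}^*)$ on $\cK^+$. Its
derivative in the direction of $\psi$ is a sum of traces of operators such as $B$.
This derivative therefore vanishes on a dense subset of $\cK^+\times_\cP\cK^-$, and
so identically. Hence $f(\psi)=f(0)=0$.
\end{proof}

\section{A variant of a theorem of Laumon}\label{sec:laumon}

Laumon \cite{La} proved that a general vector bundle on a curve has no nonzero
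nilpotent Higgs field. The direct analogue for orthogonal bundles concerns
skew-adjoint Higgs fields, which are the cotangent vectors to the moduli stack. We
need a statement about \emph{selfadjoint} ones, on a parabolic bundle on $\PP^1$
attached to $A$. Fix distinct complex numbers $z_1,\dots,z_s$.

\begin{thm}\label{verystable}
The following holds for general $A\in\cG$. Let $q$ be a selfadjoint operator on $W$
with image in $A$. Suppose that $p_iqp_i$ is raising on $W_i$ for every $i$, and
that $\sum_i qp_i/(z-z_i)$ is nilpotent for all $z\neq z_1,\dots,z_s$. Then $q=0$.
\end{thm}

\begin{proof}
Suppose not. We will construct a coherent sheaf on $\PP^1$ whose Euler
characteristic is both positive and at most zero.

\vspace{2mm}
\noindent{\bf Step 1:} \emph{The bundle.}
A general $A\in\cG$ has the following two properties.
\begin{enumerate}
\item[(a)] $A\cap\bigoplus_iW_i^{>0}=0$.
\item[(b)] The form $\sum_i z_i(p_ia,p_ia')$ on $A$ is nondegenerate.
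\end{enumerate}
For (a), the isotropic space $\bigoplus W_i^{>0}$ has dimension less than $d$, since
$W_1(0)\neq 0$. It lies in Lagrangians of both families, and a general $A$ is
transversal to one of them. For (b), take orthonormal bases of the $W_i$. As
$K_i\leq d$, their union can be split into pairs $\{w,w'\}$ with $w$ and $w'$ in
different summands. For a suitable choice of signs, the vectors
$w\pm\sqrt{-1}\,w'$ span a member of $\cG$, on which the form in (b) is diagonal
with entries $z_i-z_j\neq 0$.

Let $\cA=A\otimes\cO$ be the trivial bundle on $\PP^1$, and let $\Omega$ be the
sheaf of differentials. Consider the rational $\Omega$-valued symmetric form
$$
\beta(a,a')=\sum_i\frac{(p_ia,p_ia')}{z-z_i}\,dz .
$$
It is regular at infinity since $A$ is isotropic, and nondegenerate there by (b).
Its determinant is a rational section of a line bundle of degree $-2d=-\sum K_i$.
The pole at $z_i$ has order at most the rank of the residue of $\beta$, which is at
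most $K_i$. Hence $\det\beta$ has no zeros, its pole at $z_i$ has order exactly
$K_i$, and $p_i:A\to W_i$ is onto. Near $z_i$ we can therefore write $\cA$ as an
orthogonal sum $\cA'\oplus\cA''$, where $(z-z_i)\beta$ is unimodular on $\cA'$, and
$\beta$ is unimodular on $\cA''$. The fibres of these summands at $z_i$ are
identified with $W_i$ and with $A\cap\ker p_i$.

Filter the fibre $A$ at $z_i$ by pulling back the filtration of $W_i$, giving
$A\cap\ker p_i$ the weight $+\infty$. The sections with value at $z_i$ in a given
step of this filtration form a lattice. By the local description, these lattices
are permuted by duality with respect to $\beta$. So the sheaf $\fg$ of
endomorphisms of $\cA$ which preserve the filtrations at all the $z_i$ is stable
under taking adjoints. Let $\fk$ be its skew-adjoint part.

Let $\ft\subset\cA\otimes\cA$ be the sheaf of sections whose value at each $z_i$ has
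positive weight, and write $\ft=\fs\oplus\fa$ for its symmetric and alternating
parts. The local description shows that $\beta$ identifies $\ft$ with the sheaf of
$\Omega$-valued endomorphisms of $\cA$ having at most simple poles at the $z_i$,
with raising residues. (A raising map kills the part of weight $+\infty$.) Under
the trace form, this sheaf is $\fg^\vee\otimes\Omega$. Thus
$$
\fa=\fk^\vee\otimes\Omega,\qquad [\fk,\fs]\subset\fs .
$$
An operator $q$ as in the theorem is a symmetric element of $A\otimes A$, and it
defines a nilpotent section $\theta\in H^0(\fs)$.

\vspace{2mm}
\noindent{\bf Step 2:} \emph{The sheaf $\cF$.}
By assumption, there is an irreducible variety $\cN$ of pairs $(A,q)$, with
$q\neq 0$ as in the theorem, which dominates $\cG$. For such a pair, the
Jacobson--Morozov filtration of $\theta$ at the generic point of $\PP^1$, cf.\
\cite[\S1.6]{De}, defines a filtration of $\cA$ by subbundles $\cA_{\geq j}$. We
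call it the $\theta$-filtration. It is selfdual for $\beta$, and $\theta$ increases
its index by $2$.

Shrink $\cN$ so that it is smooth over $\cG$, so that the $\cA_{\geq j}$ fit into
subbundles over $\cN\times\PP^1$, and so that their fibres at each $z_i$ are in
constant relative position with the filtration of Step 1. Fix a point $(A,q)$ of
$\cN$ at which (a) and (b) hold.

The $\theta$-filtration induces filtrations of $\fg,\fk,\fs,\fa$ by subbundles. We
write $\fk_j=\fk_{\geq j}/\fk_{\geq j+1}$, and so on. The operator $\ad\theta$
exchanges skew-adjoint and selfadjoint endomorphisms. By the representation theory
of $\mathfrak{sl}_2$,
\begin{equation}\label{sl2}
\ad\theta:\fk_{\geq 0}\to\fs_{\geq 2}\ \text{ has torsion cokernel},\qquad
\ad\theta:\fk_{-1}\to\fs_1\ \text{ is injective}.
\end{equation}
Define
$$
\cF=(\fk\oplus\fs_{\geq 2})\big/\{(X,-[X,\theta]) : X\in\fk_{\geq 0}\},
$$
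which is an extension
\begin{equation}\label{ext}
0\to\fs_{\geq 2}\to\cF\to\fk/\fk_{\geq 0}\to 0 .
\end{equation}

\vspace{2mm}
\noindent{\bf Step 3:} \emph{We have $\chi(\cF)\geq 1$.}
Since $\theta$ is a nonzero section of $\fs_{\geq 2}$, it is enough to show that
$H^1(\cF)=0$. By \eqref{sl2}, the map $\fk\to\cF$ has torsion cokernel, so
$H^1(\fk)\to H^1(\cF)$ is onto. We show that it is also zero.

A class $\xi\in H^1(\fk)$ defines, by gluing, a deformation over $\C[\eps]$ of the
bundle $\cA$ with its form and its filtrations at the $z_i$. The deformed bundle is
trivial, because $H^1(\cO)=0$. A local trivialization at each $z_i$ maps its module
of global sections to $W_i[\eps]$. By the residue theorem, this identifies the
module with a Lagrangian $A(\eps)\subset W[\eps]$. A differential on $\PP^1$ with
simple poles is determined by its residues, so the deformation is the one attached
to $A(\eps)$ by Step 1. Lift $A(\eps)$ to a $\C[\eps]$-point of $\cN$. This gives
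deformations of $\theta$ and of the $\theta$-filtration.

The deformation of the bundle, together with its form and both kinds of
filtrations, is locally trivial. To see this, first choose a local basis adapted to
the $\theta$-filtration and to the filtration of the fibre at $z_i$, which is
possible because their relative position is constant. In this basis the deformed
form is $\beta((1+\eps S)\,\cdot\,,\cdot\,)$, for a selfadjoint rational endomorphism
$S$. The chain of lattices and the $\theta$-filtration are selfdual for both forms,
so $S$ is a section of $\fg_{\geq 0}$. Changing the basis by $1-\eps S/2$ then
trivializes the form as well.

With such local trivializations, $\xi$ is represented by a cocycle $X_{uv}$ with
values in $\fk_{\geq 0}$. The deformation of $\theta$ is given locally by
$\theta+\eps\theta_u$, with $\theta_u$ a section of $\fs_{\geq 2}$. On overlaps,
$[X_{uv},\theta]=\theta_u-\theta_v$. Hence the image of $\xi$ in $H^1(\cF)$ is zero.

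\vspace{2mm}
\noindent{\bf Step 4:} \emph{We have $\chi(\cF)\leq 0$.}
Put $\mathcal X=\cA_{\geq 1}$. Let $\mathcal X'\subset\mathcal X$ be the sheaf of
sections whose value at each $z_i$ has positive weight, and let $\nu$ be the length
of $\mathcal X/\mathcal X'$. We claim that
\begin{equation}\label{tau}
\chi(\fs_{\geq j})-\chi(\fa_{\geq j})=2\deg\mathcal X+\rk\mathcal X-\nu=:\tau
\qquad\text{for } j=1,2 .
\end{equation}
Ignore at first the conditions at the $z_i$. In the graded pieces of
$(\cA\otimes\cA)_{\geq j}$, the terms $\cA_m\otimes\cA_{m'}$ with $m\neq m'$
contribute equally to the symmetric and to the alternating part. A term
$\cA_m\otimes\cA_m$ occurs exactly for $m\geq 1$, and contributes to the difference
$$
\chi(\mathrm{Sym}^2\cA_m)-\chi(\textstyle\bigwedge^2\cA_m)=2\deg\cA_m+\rk\cA_m .
$$
Next choose a basis of the fibre at $z_i$ adapted to both of its filtrations. The
conditions at $z_i$ are the vanishing of the coefficients of those $e\otimes e'$
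which have weight at most $0$. Only the terms $e\otimes e$ contribute to the
difference. They come from the basis vectors of weight at most $0$ in the fibre of
$\mathcal X$, and there are $\nu$ of these in all. This proves \eqref{tau}.

By (a) we have $H^0(\mathcal X')=0$. Also $\deg\mathcal X\leq 0$, since
$\mathcal X$ is a subbundle of a trivial bundle. Therefore
$$
\tau=\deg\mathcal X+\chi(\mathcal X')\leq 0 .
$$
Subtracting the two cases of \eqref{tau} gives $\chi(\fs_1)=\chi(\fa_1)$. By Serre
duality and \eqref{sl2},
$$
-\chi(\fa_1)=\chi(\fk_{-1})\leq\chi(\fs_1)=\chi(\fa_1),
$$
where we use that $\fk_{-1}$ and $\fs_1$ have the same rank. So $\chi(\fa_1)\geq 0$.
Finally, $\fk/\fk_{\geq 0}$ is Serre dual to $\fa_{\geq 1}$, and \eqref{ext} gives
$$
\chi(\cF)=\chi(\fs_{\geq 2})-\chi(\fa_{\geq 1})=\tau-\chi(\fa_1)\leq 0 .
$$
This contradicts Step 3.
\end{proof}

\section{The theorem}

We need one more known result. It strengthens a theorem of Belkale and Kumar
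\cite{BK}.

\begin{thm}[Sottile \cite{So}]\label{sottile}
Let $V$ be a quadratic space of odd dimension, and take $s$ general complete
selfdual flags in $V$. Then, in every ordinary Grassmannian $\Gr(k,V)$, any $s$
Schubert cells defined by these flags meet transversally.
\end{thm}

The same then holds for general selfdual flags $F_i$ of our types, with the
Schubert cells replaced by the orbits of the stabilizers of the $F_i$ in $\GL(V)$,
since these orbits are unions of cells.

\begin{thm}\label{main}
Let $\lambda^1,\dots,\lambda^s$ be dominant weights of $H=\Spin_{2n+1}(\C)$, at
least two of which have nonzero last coordinate, and let $G=\SL_{2n}(\C)$. The
following are equivalent.
\begin{enumerate}
\item $(\pi_{\lambda^1}\otimes\cdots\otimes\pi_{\lambda^s})^H\neq 0$.
\item $(BC(\pi_{\lambda^1})\otimes\cdots\otimes BC(\pi_{\lambda^s}))^G\neq 0$.
\item The sum of the $\lambda^i$ lies in the root lattice, and
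$(\pi_{m\lambda^1}\otimes\cdots\otimes\pi_{m\lambda^s})^H\neq 0$ for some $m\geq 1$.
\item $(\lambda^1,\dots,\lambda^s)$ is an admissible Horn tuple.
\end{enumerate}
In particular, the four conditions are equivalent if one of the weights is
spinorial, or if two of them are regular.
\end{thm}

\begin{proof}
Clearly (1) implies (3). Conditions (2) and (4) are equivalent by Proposition
\ref{horn}. That proposition and Theorem \ref{HS}, applied to the weights
$m\lambda^i$, show that (3) implies (4). As for the last sentence, all four
conditions fail if exactly one weight is spinorial, and in the other cases two of
the last coordinates are nonzero.

It remains to prove that (4) implies (1). We use the notation of
\S\S\ref{sec:spinors}--\ref{sec:laumon}. By Proposition \ref{spinor}, it suffices
to show that the bundle $\cK^-$ on $\cP$ is zero. Suppose that it is not, and let
$(F,A,\psi)$ be a general point of its total space. Put
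$$
U=\psi(W)\subset V,\qquad Y=\psi^*(V)\subset A,\qquad k=\dim U\geq 1 .
$$
Theorems \ref{verystable} and \ref{sottile} apply to $A$ and $F$. Moreover, $k$ and
the position of $U$ relative to each $F_i$ are constant near our point.

\vspace{2mm}
\noindent{\bf Step 1:} \emph{The space $U$ is isotropic.}
The operator $q=\psi^*\psi$ is selfadjoint, has image in $A$, and its diagonal
blocks $\psi_i^*\psi_i$ are raising. The powers of $\sum qp_i/(z-z_i)$ have the same
traces as the powers of $\sum\psi_i\psi_i^*/(z-z_i)$, and these traces vanish by
Proposition \ref{nilpotent}. By Theorem \ref{verystable}, $q=0$.

\vspace{2mm}
\noindent{\bf Step 2:} \emph{Each $p_i(Y)$ is isotropic.}
The operator $\psi_i\psi_i^*$ has image in $U$ and kills $U^\perp\supset U$. So it
lies in $\Hom(V/U,U)$, the cotangent space of $\Gr(k,V)$ at $U$. Being raising for
$F_i$, it is conormal to the orbit of $U$ under the stabilizer of $F_i$. Since
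$\sum\psi_i\psi_i^*=0$, transversality forces $\psi_i\psi_i^*=0$ for all $i$, which
is the assertion.

\vspace{2mm}
\noindent{\bf Step 3:} \emph{Forgetting the quadratic forms.}
Let $\cY$ be the variety of quadruples $(F',U',\psi',A')$ of the following kind:
\begin{itemize}
\item $F'$ is a tuple of flags of the given types, not necessarily selfdual;
\item $U'\in\Gr(k,V)$ has the same position relative to each $F_i'$ as $U$ has
relative to $F_i$;
\item $\psi'$ is a tensor of rank $k$ in $\Lambda^-(F')\cap(U'\otimes W)$;
\item $A'\in\Gr(d,W)$ satisfies $\psi'\in V\otimes A'$.
\end{itemize}
Choosing $U'$, $F'$, $\psi'$, $A'$ in this order, we see that $\cY$ is smooth, and
is smooth over the variety of pairs $(F',U')$. We claim that the projection
$(F',U',\psi',A')\mapsto(F',A')$ is a submersion at $(F,U,\psi,A)$. It is then
dominant, so that $\cK^-\neq 0$ for general $(F',A')$, contrary to Proposition
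\ref{typeA}.

By Theorem \ref{sottile}, the map $(F',U')\mapsto F'$ is a submersion at $(F,U)$. It
therefore suffices to show that the tangent vectors to $\cY$ which keep $F$ fixed
map onto $T_A\Gr(d,W)=\Hom(A,W/A)$. Let $q\in\Hom(W/A,A)$ annihilate their image. We
use three kinds of tangent vectors.

First move $A$ in $\cG$, and extend $\psi$ as a section of $\cK^-$. This shows that
$q$ annihilates $T_A\cG$, so $q$ is a selfadjoint operator on $W$.

Next keep $\psi$ fixed, and move $A$ among the subspaces containing $Y$. This shows
that $q$ has image in $Y$. Being selfadjoint, $q$ then kills $Y^\perp=\ker\psi$.
Hence $q=\psi^*R\psi$ for some linear map $R:U\to V$.

Finally keep $U$ fixed, and replace $\psi$ by $\psi+t\eta$ with
$\eta\in\Lambda^-\cap(U\otimes W)$. The corresponding tangent vector
$\alpha\in\Hom(A,W/A)$ satisfies $\alpha\psi^*=\eta^*$ modulo $A$, so that
$0=\tr(\alpha q)=(\eta,R\psi)$. Thus
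$$
R\psi\in\big(\Lambda^-\cap(U\otimes W)\big)^\perp=\Lambda^++U^\perp\otimes W .
$$
As $\psi^*$ kills $U^\perp$, we get $q=\psi^*\phi$ for some $\phi\in\Lambda^+$.
Therefore each block $p_iqp_i=\psi_i^*\phi_i$ is raising.

By Step 2, $qp_iq=0$ for all $i$, so $\sum qp_i/(z-z_i)$ has square zero. Theorem
\ref{verystable} gives $q=0$. This proves the claim, and with it the theorem.
\end{proof}

We close with two consequences. The first is the conjecture of Kostant on the
tensor square of $\pi_\rho$, where $\rho$ is half the sum of the positive roots, in
the case of type $B$.

\begin{cor}
If $\lambda$ is a dominant weight of $\Spin_{2n+1}(\C)$ such that $2\rho-\lambda$ is
a sum of positive roots, then $\pi_\lambda$ occurs in $\pi_\rho\otimes\pi_\rho$.
\end{cor}

\begin{proof}
Chiriv\`\i, Kumar and Maffei \cite{CKM} proved that $\pi_{m\lambda}$ occurs in
$\pi_{m\rho}\otimes\pi_{m\rho}$ for some $m\geq 1$. The last coordinate of $\rho$ is
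$\frac12$, and $2\rho+\lambda$ lies in the root lattice, so Theorem \ref{main}
applies.
\end{proof}

The second concerns the symplectic group, for which saturation is known to fail. It
says that the failure can be repaired by removing at most one box from each row of
a single one of the diagrams. Let $\varpi_\lambda$ be the irreducible
representation of $\Sp_{2n}(\C)$ attached to a partition $\lambda$ with at most $n$
parts.

\begin{cor}
Suppose that $\varpi_{m\nu}$ occurs in $\varpi_{m\lambda}\otimes\varpi_{m\mu}$ for
some $m\geq 1$. Then $\varpi_\kappa$ occurs in $\varpi_\lambda\otimes\varpi_\mu$ for
some partition $\kappa$ with $\nu-\kappa\in\{0,1\}^n$.
\end{cor}

\begin{proof}
By the moment map description of the tensor cone, cf.\ \cite{BK}, the hypothesis
gives three elements with sum zero in the Lie algebra of the compact symplectic
group, lying in the orbits of $\lambda$, $\mu$ and $\nu$. So $(\lambda,\mu,\nu)$ is
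an admissible Horn triple, as is $(\omega,\omega,0)$. Such triples form a semigroup,
by Proposition \ref{horn}. By Theorem \ref{main}, $\pi_{\mu+\omega}$ occurs in
$\pi_{\lambda+\omega}\otimes\pi_\nu$.

Write $\Theta$ for characters, and identify the Cartan subalgebras and Weyl groups
of types $B_n$ and $C_n$. The Weyl denominator of type $C_n$ is $\Theta(\pi_\omega)$
times that of type $B_n$. The Weyl character formula thus gives
$$
\Theta(\pi_{\lambda+\omega})=\Theta(\pi_\omega)\,\Theta(\varpi_\lambda),\qquad
\Theta(\pi_\nu)=\sum_\kappa\Theta(\varpi_\kappa),
$$
where $\kappa$ runs over the partitions with $\nu-\kappa\in\{0,1\}^n$. Hence the
multiplicity of $\pi_{\mu+\omega}$ in $\pi_{\lambda+\omega}\otimes\pi_\nu$ equals
$\sum_\kappa\dim(\varpi_\lambda\otimes\varpi_\mu\otimes\varpi_\kappa)^{\Sp_{2n}}$,
and one of the terms must be nonzero.
\end{proof}

\end{document}
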